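# Separable rational connectedness in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a variety of dimension $n$ over an algebraically closed field whose characteristic exceeds a bound depending only on $n$. We prove that $X$ is birational to a tower of fibrations with smooth, separably rationally connected generic fibers of bounded degree, over a base all of whose normal projective models have pseudo-effective canonical divisor. There are three applications. First, the characteristic zero criteria for rational connectedness characterize separable rational connectedness. Second, globally $F$-regular varieties are separably rationally connected. Third, Tanaka's uniruledness theorem over imperfect fields has a separable and bounded form. Neither resolution of singularities nor the minimal model program is assumed in positive characteristic.

## 1. Introduction

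Tanaka [Tan] showed that the canonical divisor can only decrease under a purely inseparable base change. Combining this with bend and break, he proved that general fibers of Mori fiber spaces are rationally chain connected.

The families of rational curves found in this way may be inseparable, and they then lack most of the consequences they have in characteristic zero. This cannot always be repaired: there is a smooth Fano fourfold in characteristic two which is not separably uniruled [WW]. As with quasi-elliptic fibrations, one expects such behavior to be confined to finitely many characteristics in each dimension. Spreading out does not prove this, because the varieties in question do not form a bounded family.

Our main result is a birational structure theorem with no hypothesis on singularities. We abbreviate "separably rationally connected" to SRC.

**Theorem 1.1** (Main theorem, Theorem 4.6). *For every $n$ there are integers $p(n)$ and $d(n)$ with the following property. Let $X$ be a variety of dimension at most $n$ over an algebraically closed field $k$ of characteristic $p>p(n)$. Then there are fields*
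$$K(X)=K_0\supset K_1\supset\dots\supset K_l\supset k\qquad(l\ge0)$$
*such that:*

1. *each $K_{j-1}$ is the function field of a smooth projective SRC variety over $K_j$, of positive dimension and of degree at most $d(n)$;*
2. *each $K_{j-1}/K_j$ is tame, that is, it has log smooth reduction in codimension one (Definition 2.1);*
3. *every normal projective model of $K_l$ has pseudo-effective canonical divisor.*

Tameness allows us to lift very free curves along the tower. This gives the following criteria.

**Theorem 1.2** (Theorem 5.4). *Let $X$ be a smooth projective variety of dimension $n\geq1$ over an algebraically closed field of characteristic $p>p(n)$. The following are equivalent.*

1. *$X$ is SRC.*
2. *No nonzero subsheaf of $\Omega_X$ has pseudo-effective determinant.*
3. *$T_X$ is ample on some curve.*
4. *Two general points of $X$ are joined by a free rational curve.*

The equivalence of (1) and (4) settles, for $p>p(n)$, the problem studied by Shen [She]. Theorem 5.4 also applies to singular varieties, and we use it for the next result.

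**Theorem 1.3** (Theorem 5.5). *A projective globally $F$-regular variety of dimension $n$ over an algebraically closed field of characteristic $p>p(n)$ is SRC.*

**Remark 1.4.** Globally $F$-regular varieties are of Fano type [SS], and they are unbounded already in dimension two. They are rationally chain connected by [JLR]. Lehmann and Tanimoto [LT] proposed that smooth globally $F$-regular Fano varieties are SRC. Theorem 1.3 proves this for $p>p(n)$, without smoothness or ampleness of $-K_X$.

We also strengthen [Tan, Theorem 5.4] for varieties with nef anticanonical divisor.

**Corollary 1.5** (Corollary 5.6). *Let $X$ be a normal projective variety of dimension $n$ over a field $F$ of characteristic $p>p(n)$, with $H^0(X,\mathcal O_X)=F$. Assume that $-K_X$ is $\mathbb Q$-Cartier and nef, and that $K_X\not\equiv0$ or $X$ is not geometrically normal. Then $(X\otimes_F\overline F)_{\rm red}$ is birational to a fibration whose generic fiber is smooth, projective and SRC, of positive dimension and of degree at most $d(n)$.*

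**Remark 1.6.** The constants $p(n)$ and $d(n)$ are not effective. We do not prove Theorem 1.3 for arbitrary klt Fano varieties.

**Proof of the main theorem:** It suffices to construct one step of the tower when $K_X$ is not pseudo-effective. Take a sequence of counterexamples with $p\to\infty$. On each choose an extremal movable class $\alpha$ with $K_X\cdot\alpha<0$.

The rational functions whose poles have bounded $\alpha$-degree form a differential field of characteristic zero. Bounded linear systems cannot separate jets of arbitrarily high order, so they satisfy differential equations. Their characteristic varieties single out a foliation, and the trace of Frobenius shows that its leaves are algebraic of bounded degree. This gives a subfield $E\subset K(X)$ and a smooth model $W$ of $K(X)/E$ which comes from characteristic zero.

It remains to show that $W$ is uniruled. Let $N$ be the union of the divisors on $W$ whose $\alpha$-degree tends to zero. After the base change $E\subset E^{1/p}$, adjoint linear systems extend from $W$ at negligible cost. If $K_W$ were pseudo-effective, this would force $K_W+\delta N$ to have numerical dimension zero for small $\delta>0$. Curves on its minimal model would then represent the ray of $\alpha$ and have canonical degree zero, which is impossible.

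**Related results:** In characteristic zero, a tower as in Theorem 1.1 is obtained from resolution, [BCHM] and Birkar's boundedness theorem [Bir2]. Our proof does not use [Bir2]. Criterion (2) of Theorem 1.2 is modeled on [CDP]. In positive characteristic, Patakfalvi and Waldron [PW] refined Tanaka's formula and obtained bounds on $p$ for fibrations of small relative dimension. Separable rational connectedness of certain globally $F$-regular threefolds was proved in [GLPSTZ].

Several ideas in the proof come from elsewhere.

- Fibrations arising from small Seshadri constants appear in [HK] and [AI], and the Wronskian estimate is close to [Ete].
- Rescaling until a bounded model appears is a strategy of [Bir1].
- Fields of elements of bounded height are studied in [BDHS].
- Our use of the trace of Frobenius follows [Kee] and [MS], and the iteration in Lemma 4.4 is modeled on the Siu–Păun argument [Pău].
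- Restricting a Frobenius splitting to an intermediate cover, as in Theorem 5.5, is also used in [JLR].

## 2. Preliminaries

### 2.1. Notation

Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$, and $q$ denotes a power of $p$. Divisors are integral Weil divisors. We regard $H^0(X,D)$ as a subspace of $K(X)$ and write $\operatorname{pol}_X(g)$ for the divisor of poles of $g$. An open set is *big* if its complement has codimension at least two. For a saturated subsheaf $\mathcal G\subset T_X$, put $K_{\mathcal G}=-c_1(\mathcal G)$. Terminology on rational curves follows [Kol]. Over a non-closed field, SRC is meant geometrically.

**Definition 2.1.** Let $E\subset K$ be finitely generated fields over $k$. We call $K/E$ *tame* if, for every smooth variety $S$ with function field $E$, the extension is induced by a proper log smooth morphism $(X,B)\to(S^0,D)$. Here $S^0\subset S$ is a big open set, $D$ is a smooth divisor, $X$ is a smooth variety, and $B$ has simple normal crossings.

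### 2.2. The trace of Frobenius

Let $X$ be a normal projective variety of dimension $n$ over $k$, with function field $K$. Fix a nonzero rational $n$-form $\omega$ and put $K_X=\operatorname{div}\omega$. The iterated Cartier operator $\mathsf C^e$, where $q=p^e$, defines a nonzero additive map
$$\phi_q:K\to K,\qquad \phi_q(g)=\mathsf C^e(g\omega)/\omega,$$
with $\phi_q(h^qg)=h\phi_q(g)$. For a divisor $D$ and a reduced divisor $N$, it induces
$$F^e_*\mathcal O_X(K_X+N+qD)\longrightarrow\mathcal O_X(K_X+N+D).$$
This map is surjective where $X$ and $N$ are regular. The same holds on localizations of other models of $K$.

Fix an ample divisor $A$. A $\mathbb Q$-divisor $D$ is *big* if $D\sim_{\mathbb Q}\eta A+G$ with $\eta>0$ and $G\ge0$. It is *pseudo-effective* if $D+\eta A$ is big for all rational $\eta>0$. We use the following standard fact.

> (B) If $D$ is big and $D_q$ are divisors such that $D_q-qD$ ranges over a finite set, then $H^0(X,D_q)\ne0$ for $q\gg0$.

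**Lemma 2.2.** *Let $T\geq0$ be a divisor such that $H^0(X,T)$ contains a separating transcendence basis $x_1,\dots,x_n$ of $K/k$ and algebraically independent elements $z=(z_1,\dots,z_l)$.*

1. *Let $L$ be a divisor and $\Sigma\subset K$. Suppose that, for some $q$ and some $t\ne0$, we have $tg^q\in k(z)\cdot H^0(K_X+qL)$ for all $g\in\Sigma$. Then $s\Sigma\subset k(z)\cdot H^0(K_X+L+2nT)$ for some $s\neq0$.*
2. *If $F$ is the algebraic closure of $k(z)$ in $K$, then $sF\subset k(z)\cdot H^0(K_X+(2n+1)T)$ for some $s\ne0$.*

*Proof.* (1) The monomials $x^\gamma$ with exponents less than $q$ span $K$ over $K^q$. Hence $s=\phi_q(tx^\gamma)\ne0$ for one of them. The analogous monomials in $z$ span $k(z)$ over $k(z)^q$, so
$$tx^\gamma g^q\in k(z)^q\cdot H^0\big(K_X+q(L+2nT)\big).$$
Apply $\phi_q$.

(2) The divisor $T$ is big. By (B), for $q\gg0$ some $t\ne0$ multiplies a basis of $F/k(z)$ into $H^0(K_X+qT)$. Apply (1) with $\Sigma=F$. ∎

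Next let $u_1,\dots,u_s\in H^0(X,T)$ be algebraically independent, where $T$ is any effective divisor. Let $E\subset K$ be finite over $k(u)$. Let $W$ be a smooth projective $E$-variety of dimension $r$ with function field $K$, and let $H$ be very ample on $W$. Then $K_W=\operatorname{div}_W\omega$ is a canonical divisor of $W/E$.

For a divisor $D$ on $X$, let $\mathcal I(D)\subset K$ be the $\mathcal O_W$-module generated by $H^0(X,D)$. For a reduced divisor $N$ on $W$, let $N_X$ be the sum of the prime divisors of $X$ which define the same valuation as a component of $N$.

**Lemma 2.3.** *Let $A$ be a divisor on $W$ with $A-rH$ ample. If $\mathcal I(D)\supset\mathcal O_W(A)$, then*
$$\mathcal I\big(K_X+N_X+D+(n+1)T\big)\supset\mathcal O_W(K_W+N+A)$$
*on the big open set $W^0=W\setminus\operatorname{Sing}N$.*

*Proof.* Call a prime divisor $G$ of $X$ horizontal if $\operatorname{ord}_G$ is trivial on $E$. Such a $G$ has a center on $W$, and all but finitely many are divisors on $W$. Let $\mathcal W\subset\mathcal O_W(K_W+N)$ be the coherent subsheaf defined by
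$$\operatorname{ord}_Gg\ge-\operatorname{coeff}_G(K_X+N_X)\qquad\text{for all horizontal }G.$$
The pair $(W^0,N)$ is canonical [KM, Corollary 2.31], so $\mathcal W=\mathcal O_W(K_W+N)$ on $W^0$.

Put $V=H^0(X,D)$ and $\mathcal I=\mathcal I(D)$. Since $W$ is proper over $k(u)$, the module $\bigoplus_aH^0(W,\mathcal W\mathcal I^a)$ is finite over $k(u)\otimes\operatorname{Sym}V$. So there are an integer $a$ and a finite set $B\subset H^0(W,\mathcal W\mathcal I^a)$ with
$$H^0(W,\mathcal W\mathcal I^q)=k(u)\cdot B\cdot V^{q-a}\qquad(q\ge a).$$

Along horizontal divisors, the poles of $B$ are bounded by $K_X+N_X+aD$. Along any other prime divisor outside $\operatorname{Supp}T$, some nonzero element of $k[u]$ vanishes. After multiplying $B$ by a polynomial in $u$, we therefore have $B\subset H^0(K_X+N_X+aD+bT)$ for some $b$. For $q\gg0$ it follows that
$$H^0(W,\mathcal W(qA))\subset k(u)^q\cdot H^0\big(K_X+N_X+q(D+(n+1)T)\big).$$
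Hence $\phi_q$ maps the left side into $k(u)\cdot H^0(K_X+N_X+D+(n+1)T)$.

By Serre vanishing, $F^e_*(\mathcal W(qA))$ is $0$-regular with respect to $H$ for $q\gg0$, and so it is globally generated. It surjects onto $\mathcal O_W(K_W+N+A)$ over $W^0$. ∎

### 2.3. Movable classes on normal varieties

Let $\mathcal M(X)$ be the cone of homomorphisms $\alpha:\operatorname{Cl}(X)\to\mathbb R$ which are nonnegative on effective divisors. We write $D\cdot\alpha$ for $\alpha(D)$.

Take an alteration $g:Y\to X$ with $Y$ smooth and projective [dJ]. For $P\in\operatorname{Pic}^0(Y)_{\mathbb Q}$ and $\eta>0$, the divisor $\eta A+g_*P$ is the push-forward of a big $\mathbb Q$-divisor, so it is $\mathbb Q$-effective. Thus bigness, and the value of any $\alpha\in\mathcal M(X)$, depend only on the class in
$$\mathrm N=\big(\operatorname{Cl}(X)/g_*\operatorname{Pic}^0(Y)\big)\otimes\mathbb R.$$
This space is a quotient of $\operatorname{NS}(Y)_{\mathbb R}$, so it is finite-dimensional. The big $\mathbb Q$-divisors give exactly the rational interior points of the cone spanned by prime divisors. Hence $\mathcal M(X)$ is a closed pointed cone in $\mathrm N^\vee$, and $D$ is big if and only if it is positive on $\mathcal M(X)\setminus\{0\}$.

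**Lemma 2.4.** *If $K_X$ is not pseudo-effective, some extremal ray of $\mathcal M(X)$ has a generator $\alpha$ with the following properties.*

1. *$K_X\cdot\alpha<0$.*
2. *There is a divisor $T\ge0$ with $T\cdot\alpha\le2$ such that $H^0(X,T)$ contains a separating transcendence basis.*
3. *For every $\mathbb Q$-divisor $D$ there is a divisor $L$ with $L-D$ big and $(K_X+L)\cdot\alpha\le D\cdot\alpha+\frac12$.*
4. *If $H^0(X,D)$ separates $m$-jets at a general point, then $m\le2(n+1)D\cdot\alpha$.*

*Proof.* By Straszewicz's theorem there is an exposed ray $\mathbb R_{\ge0}\alpha$ with $e=-K_X\cdot\alpha>0$. Choose $L_0\in\mathrm N$ which is nonnegative on $\mathcal M(X)$ and vanishes there exactly on this ray.

Suppose that $T\ge0$ and that $H^0(T)$ contains a separating transcendence basis $x$. Then $dx_1\wedge\dots\wedge dx_n$ is a section of $K_X+2nT$, so $T\cdot\alpha\ge e/2n$. Rescale $\alpha$ so that the infimum of $T\cdot\alpha$ over all such $T$ is $1$. This gives (2).

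For (3), choose an integer $a$ with $0<(aK_X-D)\cdot\alpha\le e$. By compactness, $aK_X-D+tL_0$ is an interior point of the effective cone for $t\ge t_0$, and a ball of fixed radius around it lies in that cone. By Dirichlet's theorem, $tL_0$ is arbitrarily close to the class of a divisor $L_1$ for suitable $t\geq t_0$. Take $L=aK_X+L_1$.

For (4), assume $m\ge1$ and apply (3) to $\frac{n+1}mD$. By (B), the divisor $K_X+qL-\lceil(n+1)q/m\rceil D$ has a nonzero section for $q\gg0$. So $H^0(K_X+qL)$ separates $(n+1)q$-jets at a general point. There we have $\mathfrak m^{(n+1)q+1}\subset(\mathfrak m^2)^{[q]}$, and applying $\phi_q$ shows that $H^0(K_X+L)$ separates $1$-jets. Our normalization gives
$$1\le(K_X+L)\cdot\alpha\le\tfrac{n+1}mD\cdot\alpha+\tfrac12.\qquad∎$$

### 2.4. Known results in characteristic zero

Besides resolution of singularities, we use the following.

- **(Z1)** [BDPP]. A smooth projective variety which is not uniruled has pseudo-effective canonical divisor.
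- **(Z2)** [Dru], [Gon]. Let $(W,\Delta)$ be a projective $\mathbb Q$-factorial klt pair over an algebraically closed field. Suppose that $K_W+\Delta$ is pseudo-effective and that $h^0(\lfloor m(K_W+\Delta)\rfloor+H)$ is bounded in $m$ for each ample $H$. Then there is a birational contraction $W\dashrightarrow Z$ to a normal projective $\mathbb Q$-factorial variety with $K_Z+\Delta_Z\equiv0$.
- **(Z3)** [ADK]. After modifications of its source and target, a surjective morphism of projective varieties becomes a log smooth morphism of smooth projective varieties with simple normal crossing boundaries.
- **(Z4)** [Gab]. Let $\mathcal D$ be a filtered $\mathbb Q$-algebra with $\operatorname{gr}\mathcal D$ commutative and noetherian. For a left ideal $J$, the radical of $\operatorname{gr}J$ is closed under the Poisson bracket.

Fix a non-principal ultrafilter on $\mathbb N$. The expressions "almost all $i$" and $\lim$ refer to it. If $E_i$ are fields of characteristics tending to infinity, their ultraproduct $E_\infty$ has characteristic zero.

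Finitely presented data over $E_\infty$ are defined over a finitely generated subring $R$. For almost all $i$ this ring maps to $E_i$, and any given nonzero element has nonzero image. So the data *specialize* to $E_i$, and constructible properties are preserved for almost all $i$. Conversely, a sequence of $E_i$-points of a scheme of finite type over $R$ defines an $E_\infty$-point.

## 3. Field theoretic version of the main theorem

The goal of this section is Proposition 3.3. We begin with a lemma on differential fields.

Let $\mathcal K$ be a field of characteristic zero with commuting, linearly independent derivations $\partial_1,\dots,\partial_n$. Put $\mathcal T=\bigoplus\mathcal K\partial_j$ and $\mathcal D=\mathcal K[\partial_1,\dots,\partial_n]$. For a subset $V\subset\mathcal K$ containing $1$, let $J(V)\subset\mathcal D$ be the left ideal of operators which kill $V$. Let $d(V)$ be the dimension of the zero set of $\operatorname{gr}J(V)$. Equivalently, the image in $\mathcal D/J(V)$ of the operators of order at most $m$ has dimension of order $m^{d(V)}$.

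**Lemma 3.1.** *Let $\mathfrak B$ be a nonempty family of subsets of $\mathcal K$ containing $1$, closed under products $VV'=\{vv'\}$. Put $d=\max_{V\in\mathfrak B}d(V)$. Then there is a subspace $\mathcal G\subset\mathcal T$ of dimension $n-d$, closed under brackets, such that the ring $\mathcal D_{\mathcal G}$ generated by $\mathcal K$ and $\mathcal G$ has finite-dimensional image in $\mathcal D/J(V)$ for every $V\in\mathfrak B$.*

*Proof.* Every member of $\mathfrak B$ is contained in a member $V$ with $d(V)=d$, so we consider only such $V$.

**Step 1: Characteristic varieties are linear.** Give positive real weights to a basis $\theta_1,\dots,\theta_n$ of $\mathcal T$, so that $[\theta_a,\theta_b]$ has smaller weight than $\theta_a\theta_b$. This filters $\mathcal D$, and the graded ring is a polynomial ring. For $V'\in\mathfrak B$, let $\operatorname{Ch}(V')\subset\overline{\mathcal K}^n$ be the zero set of $\operatorname{gr}J(V')$. Its dimension is $d(V')$, since the filtration is comparable to the order filtration. Every irreducible component contains $0$.

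Let $P\in J(VV')$. The Leibniz rule gives an element $\Delta P\in\mathcal D\otimes_{\mathcal K}\mathcal D$ with $\Delta P(v,v')=P(vv')=0$. As $\mathcal D/J(V)$ embeds in the space of functions on $V$, and similarly for $V'$, we get
$$\Delta P\in J(V)\otimes\mathcal D+\mathcal D\otimes J(V').$$
If $\sigma$ is the symbol of $P$, then $\sigma(\zeta+\zeta')$ is the symbol of $\Delta P$. Therefore
$$\operatorname{Ch}(V)+\operatorname{Ch}(V')\subset\operatorname{Ch}(VV').$$

Let $Z$ be a $d$-dimensional component of $\operatorname{Ch}(V)$, and let $Z'$ be any component of $\operatorname{Ch}(V')$. The closure of $Z+Z'$ is irreducible, contains $Z$, and has dimension at most $d$. So it equals $Z$. Thus $Z'\subset Z$ and $Z+Z=Z$. It follows that $\operatorname{Ch}(V)=Z$ is a linear subspace, defined over $\mathcal K$ and independent of $V$.

**Step 2: Varying the weights.** For the order filtration, let $\mathcal G\subset\mathcal T$ be the space of linear equations of $\operatorname{Ch}(V)$. It is closed under brackets by (Z4). Take a basis $\xi_a$ of $\mathcal G$ and complete it by elements $\tau_b$ to a basis of $\mathcal T$. Give $\xi_a$ weight $1$ and $\tau_b$ weight $\lambda\ge1$. Step 1 gives a $d$-dimensional subspace $U^\lambda=\operatorname{Ch}(V)$, and $U^1=\{\xi=0\}$.

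Each $U^\lambda$ is cut out by linear forms $\ell$ involving only the $\xi_a$ or only the $\tau_b$. For $\lambda>1$ this follows from homogeneity. A power of each $\ell$ is the symbol of an element of $J(V)$, and that element has the same symbol for all $\lambda'$ near $\lambda$. Thus $U^{\lambda'}\subset U^\lambda$, and equality holds by dimension. So $U^\lambda$ is locally constant, and $U^\lambda=\{\xi=0\}$ for all $\lambda\geq1$.

**Step 3: Letting $\lambda$ tend to infinity.** Order the monomials $\xi^a\tau^b$ by $|b|$, then by $|a|$, then lexicographically. Call this order $\prec$. Let $\prec_\lambda$ be the order by $\lambda$-weight, with ties broken by $\prec$.

The $\prec$-leading monomials of $J(V)$ form a monomial ideal, generated by those of finitely many elements. For $\lambda\gg0$ these elements have the same leading monomials for $\prec_\lambda$. So the first initial ideal is contained in the second. They are equal, because the complement of either is a basis of $\mathcal D/J(V)$.

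By Step 2, a power of each $\xi_a$ is therefore the $\prec$-leading monomial of an element of $J(V)$. Such an element involves no $\tau_b$, so it lies in $\mathcal D_{\mathcal G}$. Division by these elements proves the lemma. ∎

**Setting 3.2.** Let $X_i$ be normal projective varieties of dimension $n$ over algebraically closed fields $k_i$ of characteristics $p_i\to\infty$. Assume that $K_{X_i}$ is not pseudo-effective. Put $K_i=K(X_i)$, and choose $\alpha_i$, $T_i$ and $x_{1,i},\dots,x_{n,i}\in H^0(T_i)$ as in Lemma 2.4.

We suppress the index $i$. Statements about these objects are meant for almost all $i$, and "bounded" and "constant" mean independent of $i$. Ultraproducts carry the subscript $\infty$.

A set $V\subset K_\infty$ containing $1$ is *bounded* if it lies in the ultraproduct of spaces $H^0(X,D)$ with $D\cdot\alpha$ bounded. Finite unions and products of bounded sets are bounded. The union $\mathcal K$ of all bounded sets is a field, because $\operatorname{pol}(g)\sim\operatorname{pol}(1/g)$.

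Put $\partial_j=\partial/\partial x_j$. If $D\ge T$ and $v\in H^0(D)$, then
$$\partial_1v=\frac{dv\wedge dx_2\wedge\dots\wedge dx_n}{dx_1\wedge\dots\wedge dx_n}\in H^0\big(\operatorname{div}(dx_1\wedge\dots\wedge dx_n)+2nD\big),$$
and similarly for the other $\partial_j$. Since $K_X\cdot\alpha<0$, the $\partial_j$ act on $\mathcal K$. Moreover every operator in $\mathcal D$ maps a bounded set into a bounded set.

**Proposition 3.3.** *In Setting 3.2, there are an integer $d<n$ and elements $u_1,\dots,u_d\in\mathcal K$, algebraically independent over $k$, such that the algebraic closure $E$ of $k(u)$ in $K$ has the following properties.*

1. *If $D\cdot\alpha$ is bounded above, then $\dim_E E\cdot H^0(X,D)$ is bounded.*
2. *If $y$ is a transcendence basis of $K/E$ consisting of elements of $\mathcal K$, then $[K:E(y)]$ is bounded. In particular, $K/E$ is separable.*
3. *The foliation $\mathcal G=\operatorname{Der}_E(K)$ on $X$ satisfies $\lim K_{\mathcal G}\cdot\alpha\le0$.*

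*Proof.* Apply Lemma 3.1 to the family of bounded sets, obtaining $d$ and $\mathcal G$. If $d(V)=n$, then $J(V)=0$, and the corresponding spaces $H^0(X,D)$ separate $m$-jets for every fixed $m$. This contradicts Lemma 2.4(4). So $d<n$. Specializing a basis, we also regard $\mathcal G$ as a space of derivations of $K$.

**Step 1: Construction of $E$.** Let $V$ be bounded. Each $v\in V$ defines a linear form $P\mapsto Pv$ on the finite-dimensional image of $\mathcal D_{\mathcal G}$ in $\mathcal D/J(V)$. Choose $b_1,\dots,b_\rho\in V$ which give a basis of the dual space. For $v\in V$ there are unique $c_j(v)\in\mathcal K$ with
$$Pv=\sum_jc_j(v)\,Pb_j\qquad(P\in\mathcal D_{\mathcal G}).$$
Apply $\xi\in\mathcal G$ and compare with the equation for $\xi P$. This gives $\xi c_j(v)=0$. Hence
$$v=\sum_jc_j(v)b_j,\qquad c_j(v)\in\mathcal K^{\mathcal G}.\tag{3.1}$$
By Cramer's rule, the set $V'$ consisting of $1$ and all the $c_j(v)$ is bounded.

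Choose $u_1,\dots,u_s\in\mathcal K^{\mathcal G}$, algebraically independent over $k$ for almost all $i$, with $s$ maximal. Let $E$ be the algebraic closure of $k(u)$ in $K$. By maximality, $\mathcal K^{\mathcal G}\subset E_\infty$. So (3.1) gives (1).

**Step 2: Separability.** Enlarge $T$, keeping $T\cdot\alpha$ bounded, so that $H^0(T)$ contains $u$ and $y$. By Lemma 2.2(2) with $z=(u,y)$, the space $H^0(K_X+(2n+1)T)$ spans $K$ over $E(y)$. So (1) bounds $[K:E(y)]$. We may choose $y$ among the $x_j$, and the degree is less than $p$. This proves (2).

By Lemma 2.2(2) with $z=u$, together with (3.1), the $K^{\mathcal G}$-span of $E$ has bounded dimension. An element outside $K^{\mathcal G}$ has degree $p$ over that field. Hence $E\subset K^{\mathcal G}$. Thus $\mathcal G\subset\operatorname{Der}_E(K)$, and $s\le d$.

**Step 3: $s=d$.** Take $V$ with $d(V)=d$. By (3.1), the restriction of an operator $P$ to $V$ is determined by the restrictions of the operators $P\circ b_j$ to $V'$. So $d(V')=d$.

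On the other hand, $V'\subset E_\infty$. Since $K/E$ is separable, the restrictions to $E$ of the operators of order at most $m$ span a space of dimension at most $\binom{m+s}s$. Hence $d\le s$. Therefore $s=d$ and $\mathcal G=\operatorname{Der}_E(K)$.

**Step 4: Proof of (3).** If $d=0$, then $K_{\mathcal G}=K_X$. Assume $d>0$, and renumber so that $\partial_1,\dots,\partial_d$ is a basis modulo $\mathcal G$.

The ideal $\operatorname{gr}J(V')$ contains the prime ideal generated by $\mathcal G$, and both have dimension $d$. So they are equal. Fix $m$ and put $\rho=\binom{m+d}d$. There are then $v_1,\dots,v_\rho\in V'$ with
$$w=\det(\partial^\gamma v_j)\ne0,\qquad\gamma\in\mathbb N^d,\quad|\gamma|\le m.$$
Choose $D$, independent of $m$ and with $D\cdot\alpha$ bounded, such that $V'$ lies in the ultraproduct of the spaces $H^0(X,D)$.

Since $\mathcal G$ kills $E$, a change of basis of $T_X/\mathcal G$ changes this matrix by a block triangular matrix. Its diagonal blocks are the symmetric powers of the change of basis. So $w$ defines a rational section of $\det(T_X/\mathcal G)^{-c}$, where $c=\rho m/(d+1)$. Moreover, multiplying all the $v_j$ by $v$ multiplies $w$ by $v^\rho$.

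At a prime divisor of $X$, divide by the $v_j$ of least order and compute $w$ with regular vector fields. This shows that the poles of $w$ are bounded by $\rho D$. Hence $\rho D+c(K_X-K_{\mathcal G})$ has a nonzero section, and
$$K_{\mathcal G}\cdot\alpha\le K_X\cdot\alpha+\tfrac{d+1}mD\cdot\alpha.$$
Take the limit in $i$, and then let $m\to\infty$. ∎

## 4. Main theorem: bounded separably rationally connected fibrations

We keep Setting 3.2 and the field $E$ of Proposition 3.3. Put $r=n-d\ge1$. Choose a transcendence basis $y_1,\dots,y_r$ of $K/E$ among the $x_j$. Enlarge $T$ so that $u_j\in H^0(T)$ for all $j$.

**Lemma 4.1.** *There is a smooth projective geometrically integral variety $W_\infty$ over $E_\infty$ whose specialization $W$ has function field $K$, and on which each $y_j$ defines a morphism to $\mathbb P^1$.*

*Proof.* The extension $K/E(y)$ is separable of bounded degree. It is spanned by $H^0(D)$ for an effective divisor $D\sim K_X+(2n+1)T$. So a general $w\in H^0(D)$ is a primitive element.

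Let $\Phi(y,w)=0$ be the irreducible relation over $E$. Its degree in $y_j$ is either $0$ or $[K:E(y_1,\dots,\widehat{y_j},\dots,y_r,w)]$. Thus $\deg\Phi$ is bounded, by Proposition 3.3(2). Since $K/E$ is separable and $E$ is algebraically closed in $K$, the polynomial $\Phi$ is geometrically irreducible. We obtain a geometrically integral hypersurface over $E_\infty$. Resolve its singularities and the maps $y_j$. ∎

We call such a $W_\infty$ a *bounded model*. Any smooth projective modification of it is again one. Given a very ample divisor $H$ on $W_\infty$, we write $\deg B=B\cdot H^{r-1}$ on $W$.

**Lemma 4.2.** *For every bounded model and every $H$, there is a constant $C$ with the following properties.*

1. *$\deg\operatorname{pol}_W(g)\le C\operatorname{pol}_X(g)\cdot\alpha$ for every $g\in K$.*
2. *If $\mathcal I(D)\supset\mathcal O_W(B)$ in codimension one, then $\deg B\le C\,D\cdot\alpha$.*
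3. *$\mathcal I(D_0)\supset\mathcal O_W(H)$ for some divisor $D_0$ with $D_0\cdot\alpha\leq C$.*

*Proof.* The divisor $P=\sum\operatorname{pol}_W(y_j)$ is nef and big. So $cP-H$ has a nonzero section for some constant $c$. The sheaf $\mathcal O_W(cP)$ is generated by monomials in $y$ which lie in $H^0(X,crT)$. This gives (3), with $D_0\sim crT$.

We prove (1). Put
$$\Delta_j(g)=[K:E(y_1,\dots,\widehat{y_j},\dots,y_r,g)]$$
if this degree is finite, and $\Delta_j(g)=0$ otherwise. Intersecting nef divisors on the graph of $g$ gives
$$\deg\operatorname{pol}_W(g)\le c^{r-1}\operatorname{pol}_W(g)\cdot P^{r-1}=c^{r-1}(r-1)!\sum_j\Delta_j(g).$$

If (1) fails, then after renumbering there is a sequence of functions $g$ with $\Delta_r(g)>0$ and $(\operatorname{pol}_X(g)\cdot\alpha)/\Delta_r(g)\to0$. Since $\Delta_r(y_r)$ is bounded, we can choose rational numbers $\lambda>0$ and integers $R\to\infty$ with
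$$\lambda\operatorname{pol}_X(g)\cdot\alpha\le1,\qquad\lambda\Delta_r(g)>R\,\Delta_r(y_r).$$
By Lemma 2.4(3), choose $L$ with $L-\lambda\operatorname{pol}_X(g)$ big and $(K_X+L)\cdot\alpha\le2$.

Put $z=(u,y_1,\dots,y_{r-1})$, and let $\Gamma$ be the regular projective curve over $k(z)$ with function field $K$. The degrees of $g$ and $y_r$ on $\Gamma$ are $[E:k(u)]$ times $\Delta_r(g)$ and $\Delta_r(y_r)$, respectively. For $q\gg0$ and $a=\lfloor\lambda q\rfloor$, Riemann–Roch gives $t_1\ne0$ with
$$t_1y_r^{qj}\in H^0(\Gamma,a\operatorname{pol}_\Gamma(g))\qquad(0\le j\le R).$$
This space lies in the $k(z)$-span of the elements $bg^h$ with $0\le h\le a$, where $b$ runs through a finite set independent of $a$. By (B), some $t_0\ne0$ multiplies all these elements into $H^0(K_X+qL)$.

Lemma 2.2(1) now gives $s\ne0$ with
$$s,\ sy_r,\ \dots,\ sy_r^R\in k(z)\cdot H^0(K_X+L+2nT).$$
These elements are linearly independent over $E(y_1,\dots,y_{r-1})$. Hence $\dim_EE\cdot H^0(K_X+L+2nT)>R$, contrary to Proposition 3.3(1).

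For (2), we may enlarge $B$ so that $\mathcal I(D)=\mathcal O_W(B)$ in codimension one. Take $0\neq v_0\in H^0(X,D)$, and then take $v_1\in H^0(X,D)$ general. Then
$$\operatorname{pol}_W(v_1/v_0)=B+\operatorname{div}_Wv_0,\qquad\operatorname{pol}_X(v_1/v_0)\le D+\operatorname{div}_Xv_0.$$
Apply (1). ∎

Fix a bounded model. For a prime divisor $G$ on $W$, put $a(G)=G_X\cdot\alpha$. In particular, $a(G)=0$ if $G$ is not a divisor on $X$. Extend $a$ additively.

**Lemma 4.3.** *There are a reduced divisor $N_\infty$ on $W_\infty$ and a constant $C'$ such that $\lim a(N)=0$, and $\deg G\le C'a(G)$ for every prime divisor $G\not\subset N$ on $W$.*

*Proof.* Let $N'$ be any reduced divisor on $W$. Apply Lemma 2.3 to $N'$ with $D=(r+1)D_0$ and $A=(r+1)H$, and then apply Lemma 4.2(2). We get
$$\deg N'\le C_1(1+a(N'))$$
for a constant $C_1$.

It follows that the prime divisors with $a(G)\le1/(2C_1)$ have total degree at most $2C_1$. Their number is thus constant for almost all $i$. Enumerate them, and let $N$ be the sum of those with $\lim a(G)=0$. Effective divisors of bounded degree form a bounded family, so $N$ is the specialization of a reduced divisor $N_\infty$.

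All other prime divisors satisfy $a(G)\ge c$ for a constant $c>0$. Take $C'=C_1(1+1/c)$. ∎

**Lemma 4.4.** *Let $\widetilde W_\infty\to W_\infty$ be a smooth projective modification on which the strict transform $\widetilde N_\infty$ of $N_\infty$ is smooth. Put $\Delta=K_{\widetilde W_\infty}+\widetilde N_\infty$. Then $h^0(m\Delta+H)$ is bounded in $m$ for every very ample $H$.*

*Proof.* We first make a purely inseparable base change. Put
$$K'=K\cdot E^{1/p},\qquad W'=\widetilde W\otimes_EE^{1/p}.$$
Let $\pi:X'\to X$ be the normalization in $K'$. For a divisor $D'$ on $X'$, put $D'\cdot\alpha=(\pi_*D'\cdot\alpha)/\deg\pi$. Since $K'^p\subset K$, Lemma 4.2(1) holds for $(X',W')$ with the same constant. Hence so does Lemma 4.2(2), and (3) holds for $\pi^*D_0$, which we again denote by $D_0$.

We have $K'^p=EK^p=K^{\mathcal G}$, so $X'$ is isomorphic, as a scheme, to the quotient $X/\mathcal G$. The canonical divisor of $X/\mathcal G$ pulls back to $K_X+(p-1)K_{\mathcal G}$ ([Eke]; see also [PW, Section 2]). The composite $X'\to X\to X/\mathcal G\simeq X'$ is the Frobenius. Therefore
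$$pK_{X'}\sim\pi^*\big(K_X+(p-1)K_{\mathcal G}\big).$$
By Proposition 3.3(3), $\lim K_{X'}\cdot\alpha\le0$.

The divisor $T'=\sum\operatorname{pol}_{X'}(u_j^{1/p})$ satisfies $T'\cdot\alpha=O(1/p)$. Also $\widetilde N_{X'}\le\pi^*N_X$. So
$$\Theta=K_{X'}+\widetilde N_{X'}+(n+1)T'\qquad\text{satisfies}\qquad\lim\Theta\cdot\alpha\le0.$$
As $\widetilde N$ is smooth, Lemma 2.3 gives the following on all of $W'$, whenever $A-rH$ is ample:
$$\mathcal I(D)\supset\mathcal O(A)\quad\Longrightarrow\quad\mathcal I(D+\Theta)\supset\mathcal O(A+\Delta).\tag{4.1}$$

Fix $m$, and choose a constant $l$ such that $(l-r)H+t\Delta$ is ample for $0\le t\le m$. Let $0\ne\sigma\in H^0(W',m\Delta+H)$. We claim that
$$\mathcal I(2lD_0+jm\Theta)\supset\sigma^j\,\mathcal O\big((2l-j)H\big)\qquad(0\le j\le l).$$
This holds for $j=0$. To pass from $j$ to $j+1$, apply (4.1) $m$ times and use $\sigma\,\mathcal O(-H)\subset\mathcal O(m\Delta)$.

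Suppose that $|m\Delta+H|$ is nonempty, and let $M$ be its moving part. Taking $j=l$ and varying $\sigma$, we see that $\mathcal I(2lD_0+lm\Theta)$ contains $\mathcal O(lM+lH)$ in codimension one. Hence, for almost all $i$,
$$\deg M\le C(2D_0+m\Theta)\cdot\alpha\le2C^2+1.$$
A nonzero section of $M$ vanishes to order at most $\deg M$ at a geometric point. So $h^0(m\Delta+H)\le\binom{\deg M+r}r$, and this is bounded independently of $m$. ∎

**Proposition 4.5.** *The variety $W_\infty$ is uniruled.*

*Proof.* Assume not. We work over the ultraproduct of the algebraic closures $\overline E$. By (Z1), $K_{W_\infty}$ is pseudo-effective.

For small rational $\delta>0$, the pair $(W_\infty,\delta N_\infty)$ is klt, and the pullback of $K_{W_\infty}+\delta N_\infty$ to $\widetilde W_\infty$ is at most $\Delta$. By Lemma 4.4 and (Z2), there is a birational contraction $W_\infty\dashrightarrow Z$ with $K_Z+\delta N_Z\equiv0$. Since $K_Z$ is pseudo-effective, $N_Z=0$ and $K_Z\equiv0$. A big open subset of $Z$ is therefore isomorphic to an open subset of $W_\infty\setminus N_\infty$.

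Specialize to $\overline E$. A general complete intersection curve of very ample divisors on $Z$ gives a curve $\Gamma\subset W_{\overline E}\setminus N$. It moves in a covering family, and $K_W\cdot\Gamma=0$.

For a divisor $D$ on $X$, let $D_W$ be its birational transform on $W$, and put
$$D\cdot\beta=D_W\cdot\Gamma.$$
Every prime divisor of $W$ outside $N$ is a divisor on $X$, by Lemma 4.3. Since $\Gamma$ avoids $N$, the form $\beta$ kills principal divisors, and $K_X\cdot\beta=0$. It is nonnegative on effective divisors and positive on $\operatorname{pol}_X(y_1)$. So $0\ne\beta\in\mathcal M(X)$.

There is a number $C''$ with $G\cdot\Gamma\le C''\deg G$ for all effective divisors $G$ on $W$. By Lemma 4.3,
$$G\cdot\beta\le C'C''\,G\cdot\alpha$$
for every prime divisor $G$ of $X$. Thus $C'C''\alpha-\beta\in\mathcal M(X)$. Since $\alpha$ spans an extremal ray, $\beta$ is a positive multiple of $\alpha$. This contradicts $K_X\cdot\alpha<0$. ∎

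**Theorem 4.6.** *Theorem 1.1 holds.*

*Proof.* By induction on the transcendence degree, it suffices to prove the following for each $n$.

> There are $p(n)$ and $d(n)$ such that, if $p>p(n)$ and $X$ is a normal projective $n$-fold with $K_X$ not pseudo-effective, then some subfield $k\subset F\subset K(X)$ satisfies (1) and (2) of Theorem 1.1.

Suppose not. For each $i$, take a counterexample $X_i$ to this statement with $p(n)=d(n)=i$. We are in Setting 3.2, so $W_\infty$ is uniruled by Proposition 4.5. Its maximal rationally connected fibration $W_\infty\dashrightarrow B_\infty$ is defined over $E_\infty$ ([Kol, IV.5]; see also [Tan, Proposition A.4]). Its generic fiber is geometrically rationally connected of positive dimension.

This generic fiber is defined over a finitely generated subfield of $E_\infty(B_\infty)$. By (Z3), we obtain a log smooth morphism $\mathcal V\to\mathcal S$ of smooth projective $\mathbb Q$-varieties with simple normal crossing boundaries, whose generic fiber is geometrically rationally connected. After shrinking $B_\infty$, we also have a morphism $B_\infty\to\mathcal S$ avoiding the boundary, such that $W_\infty$ is birational to $\mathcal V\times_{\mathcal S}B_\infty$ over $B_\infty$.

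Spread $\mathcal V\to\mathcal S$ out over an open subset of $\operatorname{Spec}\mathbb Z$, specialize, and put $F=E(B)\subset K$. For almost all $i$, the field $K$ is the function field of $\mathcal V\times_{\mathcal S}\operatorname{Spec}F$. This variety is smooth and projective of bounded degree. It is SRC because very free curves spread out. So (1) holds.

Let $S$ be a smooth variety with function field $F$. The rational map $S\dashrightarrow\mathcal S_k$ is defined on a big open set $S^0$, on which we may assume that the reduced preimage $D$ of the boundary is smooth. The fine and saturated pullback of $\mathcal V_k$ is proper and log smooth over $(S^0,D)$. It is thus log smooth over $k$, and it has a log étale resolution of singularities [Kat, Section 10]. This is the model required by Definition 2.1.

So (2) also holds for almost all $i$, which is a contradiction. ∎

## 5. Criteria for separable rational connectedness

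We first compare canonical divisors under rational maps.

**Lemma 5.1.** *Let $X$ be a normal projective variety and let $k\subset E\subset K(X)$. There is a normal projective model $S$ of $E$ such that $f:X\dashrightarrow S$ maps a big open subset of $X$ into the smooth locus of $S$. The resulting pullback $f^*$ of Weil divisors preserves pseudo-effectivity.*

*Proof.* Start with any normal projective model. Only finitely many prime divisors of $X$ have images of codimension at least two. Their valuations restrict to divisorial valuations of $E$, and we pass to a model on which these are divisors. Then every codimension one point of $X$ maps to a point of codimension at most one.

The pullback preserves effectivity and linear equivalence. The last assertion follows from this and the definition of pseudo-effectivity. ∎

**Lemma 5.2.** *Let $M$ be a variety, and let $k\subset E\subset K(\mathbb P^1\times M)$ with $E\not\subset K(M)$. If $K(\mathbb P^1\times M)/E$ is separable, then $K_S$ is not pseudo-effective for some normal projective model $S$ of $E$.*

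*Proof.* We may assume that $M$ is normal and projective. Let $t$ be a coordinate on $\mathbb P^1$. Replacing $t$ by a suitable $t^q$, we may assume $E\not\subset K(M)(t^p)$.

Take $S$ as in Lemma 5.1. On the generic $\mathbb P^1$, the bundle $f^*\Omega_S$ injects into $\mathcal O(-2)\oplus\mathcal O^{\dim M}$, and its map to $\mathcal O(-2)$ is nonzero. So $f^*K_S$ has negative degree there. ∎

**Proposition 5.3.** *Let $K$ be the function field of a smooth projective SRC variety over $E$, and assume that $K/E$ is tame. If some smooth $k$-variety with function field $E$ contains a very free rational curve, then the same holds for $K$.*

*Proof.* Let $S$ be such a variety, and take $f:(X,B)\to(S^0,D)$ as in Definition 2.1. Let $\varphi:\mathbb P^1\to S$ be a general deformation of a very free curve. It lands in $S^0$ and meets the locus where the fibers of $f$ are smooth and SRC.

For every $c\in\mathbb P^1$ we have $H^1(\varphi^*T_S(-2c))=0$, so evaluation of $1$-jets at $c$ is smooth. Meeting $D$ non-transversally at $c$ is a condition of codimension two. Hence $\varphi$ is transversal to $D$.

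It follows that $Y=X\times_S\mathbb P^1$ is log smooth over $k$, with log structure pulled back from $(X,B)$. In particular, $Y$ is smooth. A proper family over a curve with smooth SRC generic fiber has a section [dJS], so $Y\to\mathbb P^1$ has one. Every section lies in the smooth locus of this morphism, because $Y$ is smooth.

Attach sufficiently many very free curves in general fibers, and smooth the comb [Kol, II.7]. We get a section $\sigma$ with $\sigma^*T_{Y/\mathbb P^1}$ ample. The morphism $f$ is smooth along the image of $\sigma$, and the sequence
$$0\to\sigma^*T_{X/S}\to\sigma^*T_X\to\varphi^*T_S\to0$$
shows that $\sigma^*T_X$ is ample. ∎

**Theorem 5.4.** *Let $X$ be a normal projective variety of dimension $n\ge1$ over $k$, where $p>p(n)$. Consider the following conditions.*

1. *$X$ is SRC.*
2. *Some smooth variety birational to $X$ contains a very free rational curve.*
3. *If $k\subsetneq E\subset K(X)$ and $K(X)/E$ is separable, then $K_S$ is not pseudo-effective for some normal projective model $S$ of $E$.*
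4. *No nonzero subsheaf of $\Omega_X^{\vee\vee}$ has pseudo-effective determinant.*
5. *$T_X$ is ample on some complete curve in the smooth locus.*
6. *Two general points are joined by a member of a family of free rational curves in the smooth locus.*

*Conditions (1)–(3) are equivalent, and each of (4)–(6) implies them. If $X$ is smooth, all six are equivalent.*

*Proof.* Condition (2) implies (1) by [Kol, IV.3]. Under (1) or (6), there is a separable dominant map $\mathbb P^1\times M\dashrightarrow X$ whose curves join general pairs of points. They are not contracted by any dominant map to a positive-dimensional variety. So Lemma 5.2 gives (3).

Assume (3). In Theorem 1.1 the extension $K_0/K_l$ is separable, so $K_l=k$. Thus $K_{l-1}$ has a smooth projective SRC model over $k$. Repeated use of Proposition 5.3 gives (2).

Suppose that (3) fails for $E$, and take $S$ as in Lemma 5.1. The saturation of $f^*\Omega_S$ in $\Omega_X^{\vee\vee}$ has determinant $f^*K_S+R$ with $R\ge0$. This is pseudo-effective. Hence (4) implies (3).

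Assume (5), and let $\nu:C\to X$ be the normalization of the curve. After composing with a power of Frobenius, we have $H^1(\nu^*T_X(-c))=0$ for all $c\in C$. Then the deformations of $\nu$ dominate $X$, and a general one avoids any given subset of codimension two. On such a curve, pseudo-effective divisors have nonnegative degree, whereas every nonzero subsheaf of $\Omega_X^{\vee\vee}$ has negative degree. This gives (4).

Finally, a smooth projective SRC variety contains a very free rational curve [Kol, IV.3.7]. This gives (5) and (6). ∎

Recall that a normal variety $X$ is *globally $F$-regular* if, for every effective divisor $D$, the map $\mathcal O_X\to F^e_*\mathcal O_X(D)$ splits for some $e>0$.

**Theorem 5.5.** *Let $X$ be a projective globally $F$-regular variety of dimension $n$ over $k$. If $p>p(n)$, then $X$ is SRC.*

*Proof.* We verify Theorem 5.4(3). Given $E$, take $f:X\dashrightarrow S$ as in Lemma 5.1. Let $U\subset X$ be a big smooth open set which maps into the smooth locus of $S$. Let $H$ be an effective ample divisor on $S$. Then $f^*H\ne0$, because a nonconstant function has a pole on $X$.

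Choose a splitting of $\mathcal O_X\to F^e_*\mathcal O_X(f^*H)$, and put $q=p^e$. On $U$, the composite
$$f^*F^e_*\mathcal O_S(H)\longrightarrow F^e_*\mathcal O_U(f^*H)\longrightarrow\mathcal O_U$$
sends $1$ to $1$. By duality for the Frobenius of $S$, it gives a nonzero section of $f^*F^e_*\mathcal L$, where $\mathcal L=\mathcal O_S((1-q)K_S-H)$.

The natural map $f^*F^e_*\mathcal L\to F^e_*f^*\mathcal L$ is injective. Indeed, generically it is $K(X)\otimes_EE^{1/q}\to K(X)^{1/q}$, and $K(X)/E$ is separable. Hence
$$H^0\big(X,(1-q)f^*K_S-f^*H\big)\ne0.$$
If $K_S$ were pseudo-effective, then $-f^*H$ would be pseudo-effective, which is impossible. ∎

**Corollary 5.6.** *Corollary 1.5 holds.*

*Proof.* Let $Y$ be the normalization of $(X\otimes_F\overline F)_{\rm red}$, with its map $f:Y\to X$. By [Tan, Theorem 4.2], we have $K_Y+C\sim_{\mathbb Q}f^*K_X$ with $C\ge0$. Moreover $C$ can be chosen nonzero if $X$ is not geometrically normal.

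Under either hypothesis, $K_Y\cdot H^{n-1}<0$ for an ample divisor $H$. So $K_Y$ is not pseudo-effective, and the tower of Theorem 1.1 for $Y$ has $l\ge1$. ∎
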